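\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{MainThm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title{The tautological ring of $\M_g$ is not Gorenstein for large $g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Faber's Gorenstein conjecture fails in every sufficiently large genus, by constructing homology classes on moduli spaces of curves which detect tautological classes above the middle degree.
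\end{abstract}
\maketitle

\section{Introduction}

Let $\M_g$ be the moduli stack of smooth complex curves of genus $g\geq 2$, and let $\pi$ be the projection from its universal curve. Homology and cohomology always have rational coefficients. The Mumford--Morita--Miller classes
$$\kappa_i := \pi_!(c_1(\omega_\pi)^{i+1}) \in H^{2i}(\M_g)$$
generate the \emph{tautological ring} $R^*(\M_g)\subset H^{2*}(\M_g)$. By theorems of Looijenga \cite{Looijenga} and Faber \cite{Faber}, this ring vanishes above degree $g-2$, and integration against $\lambda_g\lambda_{g-1}$ over $\Mb_g$ identifies $R^{g-2}(\M_g)$ with $\bQ$. Multiplication therefore gives pairings
\begin{equation}\label{eq:pairing}
R^d(\M_g)\times R^{g-2-d}(\M_g)\lra \bQ .
\end{equation}
Faber's \emph{Gorenstein conjecture} \cite{Faber} asserts that they are perfect, which would determine all relations among the $\kappa_i$. Write $K^d_g\subset R^d(\M_g)$ for the kernel of \eqref{eq:pairing}. Our main theorem says that this kernel is large throughout a range of degrees whose length grows linearly with $g$.

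\begin{MainThm}\label{thm:Main}
There is a constant $c>0$ such that, for all sufficiently large $g$,
$$\dim K_g^d\geq e^{c\sqrt g}\qquad\text{whenever}\quad \tfrac{g-1}{2}\leq d\leq 0.504\,g .$$
\end{MainThm}

In particular, $R^*(\M_g)$ is Gorenstein for only finitely many $g$. The same follows for the tautological subring of the Chow ring, as it maps onto $R^*(\M_g)$, isomorphically in degree $g-2$. We deduce Theorem \ref{thm:Main} from a non-vanishing theorem, whose proof takes up most of the paper.

\begin{MainThm}\label{thm:Nonvanishing}
There is a constant $c>0$ such that, for all sufficiently large $g$,
$$\dim R^d(\M_g)/\kappa_1R^{d-1}(\M_g)\geq e^{c\sqrt g}\qquad\text{whenever}\quad \tfrac{g-1}{2}\leq d\leq 0.504\,g .$$
\end{MainThm}

\begin{rem}
The proof uses no computer calculation. It does use compactness and the Hilbert basis theorem, so it gives no explicit bound on $g$ and says nothing about $g=24$. We have not tried to optimise the constant $0.504$.
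\end{rem}

\subsection{Relation to the work of Morita, Faber and Pixton}
Many ways of producing relations in $R^*(\M_g)$ are known. Morita \cite{Morita} and Randal-Williams \cite{RW} obtain them by fibre integrating the $(g+1)$-st power of a class on the universal Jacobian, and Pandharipande and Pixton \cite{PP} proved the explicit relations proposed by Faber and Zagier. For $g\leq 23$ Faber found enough relations to prove his conjecture. Theorem \ref{thm:Main} shows that in large genus no method can do so. It does not decide whether the Faber--Zagier relations are complete.

The analogous conjectures for stable curves and for curves of compact type are false \cite{PT, Canning, CLS}. For smooth curves the first counterexample was found recently by Pixton \cite{Pixton}, who shows that $K^{12}_{25}\neq 0$ by a computer search for a multiple of $\lambda_g\lambda_{g-2}$ which vanishes on the boundary of $\Mb_g$. He reports that the search also succeeds for $g=27,29$ and fails for $g=24,26,28,30$, and that it appears to work only when $d=\frac{g-1}{2}$. He asks whether it gives a counterexample for every odd $g\geq 25$. As far as we know, there was previously no infinite family of counterexamples, none of even genus, and none in a degree $d\geq g/2$.

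\subsection{Relation to theorems of Teleman and Janda}
Like Pixton, we detect tautological classes using homology classes on a space of stable curves whose restrictions to the boundary vanish. We do not write these classes down. Instead we make $A=\bigoplus_g H_{2*}(\Mb_{g,1})$ into a commutative ring, in which the class $\sigma$ of a point of $\Mb_{1,1}$ acts by stabilisation. The stable homology of the mapping class group is a polynomial subring $\Lambda\subset A[\sigma^{-1}]$. If $P\in\Lambda$ and $\sigma^gP$ is \emph{integral} over $A$, then $P^k$ is realised in genus $kg+O(1)$ (Proposition \ref{prop:powers}). It is thus enough to find one suitable $P$ of degree greater than $g/2$, and integrality can be tested with valuations.

The ring $A$ behaves like the ring of functions on the space of all cohomological field theories equipped with a character of their Frobenius algebra, with $\sigma$ vanishing where that character fails to be semisimple. Two ideas are borrowed from this subject. The differential equations of Proposition \ref{prop:ode} are a universal form of those which Teleman \cite{Teleman} extracts from stable cohomology. Proposition \ref{prop:corank} is modelled on the theorem of Janda \cite{Janda} that cancellation of poles along the discriminant of a Frobenius manifold is governed by the $A_2$ singularity. Here there is no bound on the rank, so we cannot reduce to the $A_2$ singularity as Janda does. We use instead a maximum principle (Proposition \ref{prop:criterion}), an estimate at the extremal valuations (Proposition \ref{prop:F}), and a dimension count.

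\subsection{Background results}
On $\Mb_{g,n}$ we use the Arbarello--Cornalba $\kappa$-classes, which are additive under gluing. The \emph{boundary restrictions} of a homology class are its Gysin pullbacks along the gluing maps onto the boundary divisors. We use the following facts repeatedly.
\begin{enumerate}[(A)]
\item A cohomology class on $\Mb_{g,n}$ which vanishes on $\M_{g,n}$ is a sum of pushforwards along these gluing maps \cite[8.2.8]{Deligne}.
\item There is an integer $C$ such that, for $d\geq 1$ and $g\geq Cd$, the group $H^{2d}(\M_{g,n})$ is the degree $d$ part of $\bQ[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_n]$ \cite{Harer, LooijengaStable, MW}.
\item Suppose a class is pushed forward from the product of moduli spaces attached to a stable graph. Its boundary restrictions are sums of two kinds of terms: the cap product with $-\psi-\psi'$ at one edge, and the boundary restrictions taken at one vertex \cite[Appendix A]{GrP}.
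\end{enumerate}

\section{Homology classes and graphs}

\subsection{Tensors}
For a finite set $I$ put
$$V(I):=\bigoplus_{g\geq 0}H_{2*}(\Mb_{g,\{0\}\sqcup I}),\qquad A:=V(\emptyset),\qquad V:=V(\{1\}).$$
The two unstable summands are defined to be $\bQ\cdot 1\subset A$ and $\bQ\cdot\iota\subset V$. We call the point $0$ the \emph{root} and the other points \emph{legs}, and write elements of $V(I)$ as multilinear forms, with one argument for each leg. Gluing gives three operations.
\begin{enumerate}[(i)]
\item \emph{Substitution} glues the root of a class $\gamma$ to a leg of a class $\alpha$. We denote it by writing $\hat\gamma$ in that argument of $\alpha$. The element $\iota$ is the identity for this operation, so $\gamma=\iota(\hat\gamma)$. When $\gamma=[\Mb_{0,n+1}]$ we write $m_n(z_1,\ldots,z_n)$ for $\hat\gamma$, and we put $z\cdot w:=m_2(z,w)$.
\item The \emph{product} $V(I)\otimes V(J)\to V(I\sqcup J)$ is $\alpha\alpha':=\iota(\hat\alpha\cdot\hat\alpha')$, with unit $1$.
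\item \emph{Contraction} glues two legs together. Writing $v\in V$, without a hat, in an argument of $\alpha$ means that we form $\alpha v$ and contract the two legs concerned. We put $\langle v,v'\rangle:=v(v')$.
\end{enumerate}
An expression built from these operations is a stable graph with a homology class at each vertex. As $\Mb_{0,n}$ is connected, a trivalent genus zero subtree may be replaced by any other with the same ends. It follows that the product is commutative and associative, that contraction and substitution into a leg of $\alpha$ are $A$-linear in $\alpha$, and that
\begin{equation}\label{eq:character}
\iota(z\cdot w)=\iota(z)\iota(w),\qquad \alpha(z\cdot\iota)=\iota(z)\,\alpha(\iota).
\end{equation}
Define
$$\sigma:=\langle\iota,\iota\rangle\in H_0(\Mb_{1,1}),\qquad b(z,w):=\iota(m_3(z,w,\iota))\in H_2(\Mb_{1,3}),\qquad \mu(w):=b(\iota,w).$$
An element of $V(I)[\sigma^{-1}]$ is \emph{regular} if it lies in the image of $V(I)$.

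Pulling back the associativity relation along the map which forgets a leg $w$ gives
$$m_3(w,z\cdot z',a)+m_3(w,z,z')\cdot a=m_3(w,z,z'\cdot a)+z\cdot m_3(w,z',a).$$
On putting $a=\iota$ and using \eqref{eq:character}, this becomes
\begin{equation}\label{eq:wdvv}
b(w,z\cdot z')+\sigma\,\iota(m_3(w,z,z'))=\iota(z')\,b(w,z)+\iota(z)\,b(w,z').
\end{equation}
Write $\pi^!$ for pullback along the map which forgets $w$, with $\pi^!\iota=0$. Set $\nabla_w1=0$ and
$$\nabla_w\alpha:=\pi^!\alpha+\sigma^{-1}b(w,\hat\alpha)\in V(I\sqcup\{w\})[\sigma^{-1}].$$

\begin{lem}\label{lem:nabla}
The operator $\nabla$ satisfies the Leibniz rule, so it extends to $V(I)[\sigma^{-1}]$. It commutes with contractions, and
$$\nabla_w\big(\alpha(\hat\gamma)\big)=(\nabla_w\alpha)(\hat\gamma)+\alpha\big(\widehat{\pi^!\gamma}\big),\qquad \nabla_z\nabla_w=\nabla_w\nabla_z .$$
\end{lem}
\begin{proof}
On the class of a graph, $\pi^!$ acts as a sum over the vertices. This gives the claims about contraction and substitution. It also gives
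$$\pi^!(\alpha\alpha')=(\pi^!\alpha)\alpha'+\alpha(\pi^!\alpha')+\iota(m_3(w,\hat\alpha,\hat\alpha')),$$
so the Leibniz rule follows from \eqref{eq:wdvv}.

The commutator $N=[\nabla_z,\nabla_w]$ is a derivation, and $N(\alpha(\hat\gamma))=(N\alpha)(\hat\gamma)$ because $\pi^!\pi^!\gamma$ is symmetric. It therefore suffices to show that $N\iota=0$. The first equation of \eqref{eq:character} gives $(N\iota)(a\cdot a')=(N\iota)(a)\iota(a')+\iota(a)(N\iota)(a')$. Putting $a'=\iota$ and using the second equation leaves $\sigma\,(N\iota)(a)=0$.
\end{proof}

\subsection{Interior classes}
\begin{defn}
A class in $V(I)$ is \emph{interior} if its cap product with $\psi_0$ and all its boundary restrictions vanish. We count $1$ and $\iota$ as interior. An element of $V(I)[\sigma^{-1}]$ is \emph{stably interior} if it has the form $\sigma^{-n}\alpha$ with $\alpha$ interior.
\end{defn}

By (C), products of interior classes are interior. So is the contraction of legs $i$ and $j$ of an interior class which is annihilated by $\psi_i+\psi_j$.

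Let $\Lambda=\bQ[t_1,t_2,\ldots]$ with $\deg t_j=j$, and put $\tau(u)=\exp\sum_{j}t_ju^j$. To each leg $i$ attach a series $v_i(u)=\sum_kv_{i,k}u^k$ with indeterminate coefficients. The \emph{symbol} of a class $\alpha$ of genus $g$ is
$$\sigma^g\int_\alpha\exp\Big(-\sum_{j\geq 1}t_j\kappa_j\Big)\prod_{i\in I}v_i(\psi_i),$$
and the symbol of $\iota$ is $v(0)$. The symbol is multiplicative, so it extends to $V(I)[\sigma^{-1}]$.

\begin{lem}\label{lem:symbol}
The symbol is a bijection from the stably interior elements of $V(I)[\sigma^{-1}]$ to the elements of $\Lambda[\sigma^{\pm1}][v_{i,k}]$ which are linear in each $v_i$. Moreover $\sigma^{Cj}t_j$ is the symbol of an interior class.
\end{lem}
\begin{proof}
The interior classes in $H_{2d}(\Mb_{g,\{0\}\sqcup I})$ form the dual of the quotient of $H^{2d}$ by the multiples of $\psi_0$ and the pushforwards from the boundary. When $g\geq Cd$, facts (A) and (B) identify this quotient with the degree $d$ part of the polynomial ring on the $\kappa_j$ and the $\psi_i$, $i\in I$. Any class is moved into this range by a power of $\sigma$.
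\end{proof}

From now on we regard $\Lambda[\sigma^{\pm1}]$ as a subring of $A[\sigma^{-1}]$. The next proposition is our source of interior classes outside the stable range.

\begin{prop}\label{prop:powers}
Suppose that $\Psi\in\Lambda[\sigma^{\pm1}]$ is integral over $A$. Then there is an $r$ such that $\sigma^r\Psi^k$ is the symbol of an interior class for every $k\geq 0$.
\end{prop}
\begin{proof}
Consider
$$M:=V(\{1,2\})\oplus\bigoplus_{h\geq 0,\ h'\geq 1}H_{2*}(\Mb_{h,\{0,1\}}\times\Mb_{h',1}),$$
where for $h=0$ the first factor is read as a point, with class $\iota$. Taking products at the point $0$ makes $M$ an $A$-module. Let $\varrho:A\to M$ send $1$ to $0$, and send a class $\alpha$ of positive genus to its boundary restrictions together with $-\iota\times(\psi_0\cap\alpha)$ in the summand $h=0$. The kernel of $\varrho$ consists of the interior classes. By (C), $\varrho$ is a derivation: the two edges of the graph defining $\alpha\alpha'$ account for the terms with $h=0$ in $\varrho(\alpha)$ and $\varrho(\alpha')$, and its vertices account for the other terms. Also $\varrho(\sigma)=0$.

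By integrality there are an integer $r_1$ and a finitely generated subalgebra $A_1\subset A$ containing $\sigma$ such that every $\sigma^{r_1}\Psi^k$ is the image of some $\alpha_k\in A_1$. Since $\Psi$ is stably interior, each $\varrho(\alpha_k)$ is annihilated by a power of $\sigma$. All the $\varrho(\alpha_k)$ lie in the $A_1$-module spanned by the values of $\varrho$ on the generators of $A_1$. This module is noetherian, so a single power $\sigma^{r_2}$ annihilates them all. Hence $\sigma^{r_2}\alpha_k$ is interior for all $k$.
\end{proof}

\subsection{Differential equations}
Put $T:=\sigma^{-1/2}\tau(u)$, where the square root is formal. Let $S=S_u\in V[\sigma^{-1}][[u]]$ be the series of stably interior elements with symbol $v(u)/\tau(u)$. Its constant term is $\iota$.

\begin{prop}\label{prop:ode}
We have
\begin{align}
u\nabla_w\log T&=\iota(w)-S(w),\label{eq:a}\\
u\nabla_wS(z)&=S(w)S(z)-S(w\cdot z),\label{eq:b}\\
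\langle S_u,S_{-u}\rangle&=\sigma/(\tau(u)\tau(-u)).\label{eq:c}
\end{align}
\end{prop}
\begin{proof}
We show that in each case the difference of the two sides is stably interior, and then compare symbols. Write $D_{ij}$ for the divisor on which the points $i$ and $j$ collide.

The class $b$ is that of a map $\Mb_{0,4}\to\Mb_{1,3}$. On it $\psi_0$ has degree $0$, while $\kappa_1$ and the $\psi$-classes of the two legs have degree $1$. It meets the divisor on which the legs collide once. Its intersection number with the divisor of irreducible nodal curves is zero, since its two nodes contribute $-1$ each and the two other boundary points of $\Mb_{0,4}$ contribute $1$ each. It misses the remaining boundary divisors.

Let $\alpha\in V(I)$ be interior of positive genus. Then $\psi_0\cap\pi^!\alpha=(D_{0w})_*\alpha$. The only boundary restrictions of $\pi^!\alpha$ which can be non-zero are those to the $D_{iw}$ with $i\in\{0\}\sqcup I$, and each of these is $\alpha$. The class $\sigma\pi^!\alpha+b(w,\hat\alpha)$ is annihilated by $\psi_0$, and each of its summands is a graph with one edge, joining a vertex of genus one which carries the root to one other vertex. By (C), its boundary restrictions consist of $\sigma\alpha$ on each $D_{iw}$ with $i\in I$, and four more terms. These cancel in pairs.
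\begin{itemize}
\item Consider the divisor on which a genus one component carries the root alone. The edge of the first summand contributes $-(D_{0w})_*\alpha\times[\mathrm{pt}]$, and the boundary restriction of $b$ contributes the negative of this.
\item Consider the divisor on which a genus one component carries just the root and $w$. The restriction of $\pi^!\alpha$ to $D_{0w}$ contributes $\alpha\times[\mathrm{pt}]$, and the edge of the second summand contributes the negative of this.
\end{itemize}
Hence $\nabla_w\log T$ is stably interior, and $\nabla_wS(z)$ fails to be so only through its restriction $S$ to $D_{zw}$. Likewise $S(w\cdot z)$ fails only through its restriction $-\psi\cap S$ to $D_{zw}$. By Lemma \ref{lem:symbol} we have $\psi\cap S_u=uS_u$. So $u\nabla_wS(z)+S(w\cdot z)$ is stably interior. The product $S_uS_{-u}$ is annihilated by $\psi_1+\psi_2$, so its contraction is stably interior too.

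Now let $v'$ be the series attached to $w$, and write $v'/\tau=\sum_k s_ku^k$. We have
$$\kappa_j=\pi^*\kappa_j+\psi_w^j,\qquad \psi_i^k=\pi^*\psi_i^k+D_{iw}\,\pi^*\psi_i^{k-1},\qquad \pi_*\psi_w^{j+1}=\kappa_j,$$
with $\kappa_0=2g-1+|I|$, and the vertex $b$ contributes a factor $v'_1-t_1v'_0=s_1$. It follows that $\nabla_w$ acts on symbols as the derivation
$$\sigma\mapsto 2s_1\sigma,\qquad t_j\mapsto -s_{j+1},\qquad v(u)\mapsto s_1v(u)+s_0\frac{v(u)-v(0)}{u}.$$
So $u\nabla_w$ sends $\log T$ to $s_0-v'/\tau$, and sends $v/\tau$ to $vv'/\tau^2-v(0)v'(0)/\tau$. These are the symbols of the right-hand sides of \eqref{eq:a} and \eqref{eq:b}. Finally, contraction multiplies a symbol by $\sigma$ and replaces the two series concerned by $1$, which gives \eqref{eq:c}.
\end{proof}

\section{A criterion for integrality}

\subsection{A constant vector}
Let $V^x(I):=\bigoplus_nV(I\sqcup\{1,\ldots,n\})_{S_n}$ and $A^x:=V^x(\emptyset)$. We write the letter $x$ in each of the $n$ new arguments. All the operations above extend to these spaces, as does the notion of a regular element. Put $x_1=x$ and $x_n=m_n(x,\ldots,x)$, and
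$$\partial_n:=\nabla_{x_n},\qquad y_n:=\iota(x_n),\qquad b_n:=b(x,x_n).$$
Abbreviate $\partial=\partial_1$ and $y=y_1$, so that $y_2=y^2$ and $\partial_ny=b_n/\sigma$. For $n\geq 2$, Lemma \ref{lem:nabla} gives
\begin{equation}\label{eq:comm}
[\partial,\partial_n]=\partial_{n+1},\qquad \partial y_n=\partial_ny+y_{n+1}.
\end{equation}
Finally put $\delta:=\partial_2-2y\partial$.

\begin{lem}\label{lem:delta}
\begin{enumerate}[(i)]
\item The operators $\delta$ and $b_1\nabla_w-b(x,w)\partial$ preserve regular elements.
\item We have $\delta y=-y_3$, $\delta\sigma=-2b_1$ and $\delta b_1=-\sigma y_4-2b_3$.
\item The element $\sigma^{-1}\big(\mu(z)\mu(w)-b(\iota,\iota)b(z,w)\big)$ is regular.
\end{enumerate}
\end{lem}
\begin{proof}
Equation \eqref{eq:wdvv} says that $(\delta\iota)(w)=-\iota(m_3(w,x,x))$, which is regular. As $\alpha=\iota(\hat\alpha)$, it follows that $\delta$ preserves regular elements. Taking $w=x$ gives $\delta y$, and taking $w=\iota$ gives $\delta\sigma=2\langle\delta\iota,\iota\rangle=-2b_1$. Hence
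$$[\sigma\nabla_w,\delta]=\sigma\nabla_{m_3(w,x,x)}+2\big(b_1\nabla_w-b(x,w)\partial\big),$$
which proves (i), since $\sigma\nabla$ preserves regular elements. Applying the second operator of (i) to $\iota(z)$ and putting $x=\iota$ gives (iii). Lastly $[\partial,\delta]=\partial_3-2(\partial y)\partial$, so
$$\delta(\partial y)=-\partial y_3-\partial_3y+2(\partial y)^2=-y_4-2b_3/\sigma+2b_1^2/\sigma^2 .$$
As $b_1=\sigma\,\partial y$, this gives the formula for $\delta b_1$.
\end{proof}

\subsection{Oscillatory integrals}
Let $U=hs^2/2+O(s^3)$ be a power series over a $\bQ$-algebra, with $h$ invertible, and let $G$ be a power series in $s$ and $\hbar$. We write $\int e^{U/\hbar}G\,ds$ for the formal stationary phase expansion at $s=0$, normalised to be a power series in $\hbar$ with constant term $h^{-1/2}G(0,0)$. Change of variables, integration by parts, differentiation under the integral sign and Fourier inversion all hold for these expansions, the last up to a constant factor. Indeed, each amounts to a sequence of polynomial identities in $h^{-1}$ and the Taylor coefficients, and these follow from the method of stationary phase \cite[\S 7.7]{Hormander}.

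We regard $P\in\Lambda_d$ as a function $P(\tau)$ of a series $\tau$ with constant term $1$. Rescaling the variable by $a$ multiplies this function by $a^d$. For $i=0,1$ let
$$I_i(u):=\int e^{(\eta^2/2-\eta^3/3)/u}\,\eta^i\,d\eta\in\bQ[[u]].$$

\begin{defn}
Give the variable $p_j$ weight $j$. The \emph{order} $\ord P$ is the least weight of a monomial which occurs in the polynomial
\begin{equation}\label{eq:order}
P\big((1+p_3u+p_6u^2+\cdots)I_0(u)+(p_1+p_4u+p_7u^2+\cdots)I_1(u)\big).
\end{equation}
\end{defn}
The series in \eqref{eq:order} is a reparametrisation of the one which defines the Faber--Zagier relations \cite{PP}. Note that $\ord(PP')\geq\ord P'$.

\begin{lem}\label{lem:airy}
Let $P\in\Lambda_d$ have $\ord P\geq 3d-g$. Let $f=a\eta^2/2+\sum_{j\geq 3}f_j\eta^j$ and $G=1+\sum_{i+k>0}G_{ik}\eta^i\hbar^k$ have indeterminate coefficients. Then
$$a^gP\Big(a^{1/2}\int e^{f/\hbar}G\,d\eta\Big)$$
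is a polynomial in $a$, the $f_j$ and the $G_{ik}$.
\end{lem}
\begin{proof}
It is a polynomial in $a^{\pm 1}$, the $f_j$ and the $G_{ik}$. So it suffices to show that it lies in $\Bbbk[[a]]$, where $\Bbbk$ is an algebraic closure of $\bQ(f_j,G_{ik})$. By versality of the standard unfolding of the $A_2$ singularity, there is a change of variable over $\Bbbk[[a]]$ taking $f$ to a cubic polynomial. After a translation we may assume that it fixes $\eta=0$ and takes $f$ to $a'\eta^2/2-\eta^3/3$. Comparing second derivatives shows that $a'$ is a unit multiple of $a$.

Integration by parts replaces $\eta^{n+2}$ by $a'\eta^{n+1}+n\hbar\eta^{n-1}$. The new amplitude can therefore be replaced by $c_0+c_1\eta$, where $c_i\in\Bbbk[[a,\hbar]]$ and $c_0$ is a unit. Rescale $\eta$ by $a'$ and put $u=\hbar/a'^3$. The normalised integral becomes the series in \eqref{eq:order}, with each $p_j$ divisible by $a^j$. So the value of $P$ on the original series in $\hbar$ lies in $a^{\ord P-3d}\Bbbk[[a]]$.
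\end{proof}

\begin{prop}\label{prop:corank}
Let $P\in\Lambda_d$ have $\ord P\geq 3d-g$. Then $b_1^n\sigma^gP\in A^x[\sigma^{-1}]$ is regular for some $n$.
\end{prop}
\begin{proof}
Let $B=A^x[\sigma^{-1},b_1^{-1}]$, and let $B_0\subset B$ be the image of $A^x[b_1^{-1}]$. We must show that $\sigma^gP\in B_0$. Following Maslov's treatment of caustics, we show that the Fourier transform of $T$ in the direction $x$ has no pole along $\sigma=0$.

Put $h=\partial y=b_1/\sigma$, so that $h^{-1}\in B_0$. By Lemma \ref{lem:delta} the derivations
$$\delta,\qquad \partial_y:=h^{-1}\partial,\qquad \partial'_n:=\partial_n-(b_n/b_1)\partial$$
preserve $B_0$. Let $\mathcal D$ be the ring of operators generated by them and $B_0$. It acts on $b_1^{-1/2}B$ and preserves $b_1^{-1/2}B_0$. Put $\hbar=-u$ and define
$$U(s):=\sum_{k\geq 2}\frac{s^k}{k!}\partial^{k-1}y,\qquad T(s):=e^{s\partial}T,\qquad G_n:=\int e^{U/\hbar}s^nT(s)\,ds\in b_1^{-1/2}B[[\hbar]].$$
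Since $\partial U=U'(s)-hs$ and $\partial T(s)=T'(s)$, integration by parts gives
\begin{equation}\label{eq:Gn}
G_{n+1}=-\hbar\,\partial_yG_n-n\hbar\, h^{-1}G_{n-1}.
\end{equation}
Hence $G_n\in\hbar^{\lceil n/2\rceil}\mathcal D[\hbar]\,G_0$.

Equations \eqref{eq:a} and \eqref{eq:b} give
\begin{equation}\label{eq:heat}
(y+\hbar\partial)^2T=S(x_2)\,T=(y_2+\hbar\partial_2)T .
\end{equation}
We apply $e^{s\partial}$ to this equation. By \eqref{eq:comm},
$$e^{s\partial}\partial_2=\sum_{n\geq 0}\frac{s^n}{n!}\partial_{n+2}e^{s\partial},\qquad e^{s\partial}y_2=\sum_{n\geq 0}\frac{s^n}{n!}\big(y_{n+2}+s\,\partial_{n+2}y+\partial_{n+2}U\big).$$
(For the second formula, apply the first to a new symbol $U_0$ with $\partial_nU_0=y_n$ for all $n\geq 1$. This respects $[\partial,\partial_n]=\partial_{n+1}$ by \eqref{eq:comm}, and $e^{s\partial}U_0=U_0+sy+U$.) Now multiply by $e^{U/\hbar}$ and integrate. As $e^{s\partial}y=y+U'(s)$, the left-hand side of \eqref{eq:heat} becomes $y^2G_0$, so
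$$y^2G_0=\sum_{n\geq 0}\frac1{n!}\Big((y_{n+2}+\hbar\partial_{n+2})G_n+\frac{b_{n+2}}{\sigma}G_{n+1}\Big).$$
Substitute \eqref{eq:Gn} in the last term, cancel $y^2G_0$, and divide by $\hbar$. We obtain
$$0=\partial'_2G_0+\sum_{n\geq 1}\frac1{n!}\Big(\partial'_{n+2}G_n+y_{n+2}\frac{G_n}{\hbar}-n\frac{b_{n+2}}{b_1}G_{n-1}\Big).$$
The right-hand side is an element of $\mathcal D[[\hbar]]$ applied to $G_0$. The constant term of this operator is
$$\partial_2'-y_3\partial_y-\frac{b_3}{b_1}-\frac{y_4}{2h},$$
and $\partial'_2-y_3\partial_y=\delta$ because $\delta y=-y_3$.

Suppose that $\varphi\in b_1^{-1/2}B$ satisfies $\delta\varphi-c\varphi\in b_1^{-1/2}B_0$ for some $c\in B_0$. If $\sigma^k\varphi\in b_1^{-1/2}B_0$ with $k\geq 1$, then the equation
$$\delta(\sigma^k\varphi)=-2kb_1\sigma^{k-1}\varphi+\sigma^k\delta\varphi$$
shows that $\sigma^{k-1}\varphi\in b_1^{-1/2}B_0$. So $\varphi\in b_1^{-1/2}B_0$. Applying this to the coefficients of $G_0$ in turn, we find that $G_0\in b_1^{-1/2}B_0[[\hbar]]$.

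It remains to invert the transform. Let $s(\eta)$ solve $U'(s)=\eta$, and put $f(\eta)=U(s(\eta))-\eta s(\eta)$. Substituting $s=s(\eta)$ turns $e^{s\partial}$ into $e^{\eta\partial_y}$. Thus $f(0)=f'(0)=0$ and $f''=-e^{\eta\partial_y}h^{-1}\in B_0[[\eta]]$. Expanding at the critical point $s(\eta)$ we get
$$\int e^{(U(s)-s\eta)/\hbar}T(s)\,ds=e^{f(\eta)/\hbar}\,e^{\eta\partial_y}G_0 .$$
The series $G=b_1^{1/2}e^{\eta\partial_y}G_0$ lies in $B_0[[\eta,\hbar]]$ and has constant term $1$. Fourier inversion, evaluated at $s=0$, gives $\tau=a^{1/2}\int e^{f/\hbar}G\,d\eta$ with $a=f''(0)=-\sigma/b_1$. Lemma \ref{lem:airy} now shows that $\sigma^gP\in B_0$.
\end{proof}

\subsection{A maximum principle}
By a \emph{seminorm} we mean a multiplicative ultrametric seminorm $|\cdot|:A\to[0,1]$ with $|\sigma|\neq 0$. It is trivial on $\bQ$ and extends to $A[\sigma^{-1}]$. It is induced by a homomorphism from $A$ to the valuation ring $\cO$ of a complete algebraically closed field $K$, and we use the same letters for elements of $A$ and their images in $K$. We write $W=V\otimes_AK$, and $L\subset W$ for the $\cO$-span of $V$.

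\begin{defn}
A seminorm is \emph{degenerate} if $|b(z,w)|\leq|\sigma|$ and $|b(\mu,w)|\leq|\sigma|^{3/2}$ for all $z,w\in V$.
\end{defn}

\begin{prop}\label{prop:criterion}
Let $P\in\Lambda_d$ have $\ord P\geq 3d-g$, and suppose that $|\sigma^gP|\leq 1$ for every degenerate seminorm. Then $\sigma^{g+1}P$ is integral over $A$.
\end{prop}
\begin{proof}
Put $\Phi=\sigma^gP$. We first show that $|\Phi|\leq 1$ for every seminorm. This is clear if $|\sigma|=1$. Otherwise we may raise the seminorm to a power so that $|\sigma|=e^{-1}$. The seminorms normalised in this way form a closed subset of $[0,1]^A$, on which $|\Phi|$ is continuous. If the claim fails, we can therefore choose one at which $|\Phi|$ attains its maximum $e^a$, with $a>0$. Then
\begin{equation}\label{eq:extremal}
|\Phi|'\leq(|\sigma|')^{-a}\quad\text{for every seminorm }|\cdot|'.
\end{equation}
We obtain a contradiction by showing that the chosen seminorm is degenerate.

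For $z\in W$, putting $x=z$ defines a homomorphism $\phi_z:A^x\to K$ which extends $A\to K$. Call $z$ \emph{bounded} if $\phi_z(A^x)\subset\cO$. We claim that
\begin{equation}\label{eq:bounded}
|b(z,z)|\leq|\sigma|\quad\text{for all bounded }z.
\end{equation}
Let $\vartheta$ be the $A$-linear derivation of $A^x$ which replaces one argument $x$ by $x_3$, summed over these arguments. Then $\vartheta b_1=2b_3$. Consider the ring homomorphism
$$A^x[\sigma^{-1}]\lra K[[s]],\qquad \alpha\longmapsto\alpha(s):=\sum_{n\geq 0}\frac{s^n}{n!}\phi_z\big((\delta+\vartheta)^n\alpha\big).$$
It sends regular elements into $\cO[[s]]$, and so to analytic functions on the disc $|s|<1$. By Lemma \ref{lem:delta},
$$\sigma'(s)=-2b_1(s),\qquad b_1'(s)=-y_4(s)\sigma(s).$$
This system is linear and $\sigma(0)\neq 0$, so $\sigma(s)$ and $b_1(s)$ have no common zero in the disc. For large $n$ both $\sigma^n\Phi$ and $b_1^n\Phi$ are regular, the latter by Proposition \ref{prop:corank}. Hence $\Phi(s)$ is analytic on the whole disc.

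If \eqref{eq:bounded} fails for $z$, choose $r<1$ with $r|b(z,z)|>|\sigma|$. The Gauss norm $|\sum a_ns^n|_r=\max|a_n|r^n$ pulls back to a seminorm on $A$ with $|\sigma|_r>|\sigma|$. By \eqref{eq:extremal},
$$e^a=|\Phi(0)|\leq|\Phi|_r\leq|\sigma|_r^{-a}<e^a,$$
which is absurd. This proves \eqref{eq:bounded}.

Elements of $L$ are bounded, so $|b(\iota,\iota)|\leq|\sigma|$. If $\alpha$ is a class with $j$ legs, then applying Lemma \ref{lem:delta} (iii) $j$ times gives
$$|\alpha(\mu,\ldots,\mu)|^2=|(\alpha\alpha)(\mu,\ldots,\mu)|\leq|\sigma|^j .$$
Thus every element of $L+\cO\sigma^{-1/2}\mu$ is bounded. Polarising \eqref{eq:bounded} on this module shows that the seminorm is degenerate. This is the desired contradiction, so $|\Phi|\leq 1$ for every seminorm.

Now suppose that $\sigma\Phi$ is not integral. By the valuative criterion there is a valuation $\nu$ on $A[\sigma^{-1}]$, of arbitrary rank, which is non-negative on $A$ and has $\nu(\sigma\Phi)<0$. Necessarily $\nu(\sigma)>0$. The formula
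$$-\log|\alpha|=\sup\{p/q : p\geq 0,\ q>0,\ q\nu(\alpha)\geq p\nu(\sigma)\}$$
then defines a seminorm on $A$ with $|\Phi|\geq e$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:Nonvanishing}}

We need polynomials which are small at degenerate seminorms. Our first proposition gives generators of $\Lambda$ whose genus exceeds twice their degree by only one. The second gives a single polynomial which, at degenerate seminorms, behaves as if its genus were less than twice its degree.

\begin{prop}\label{prop:Pk}
For each $k\geq 1$ there is a $P_k\in\Lambda_k$, in which $t_k$ has non-zero coefficient, such that $\sigma^{2k+1}P_k$ is regular.
\end{prop}
\begin{proof}
Let $g=2k+1$ and
$$B_0(u)=\sum_{m\geq 0}\frac{(4m-1)!!}{m!}\Big(\frac u4\Big)^m,\qquad B_2(u)=\sum_{m\geq 0}\frac{1+4m}{1-4m}\,\frac{(4m-1)!!}{m!}\Big(\frac u4\Big)^m ,$$
where $(-1)!!=1$. On $\Mb_{g,n}$ put
$$\mathsf K=\sum_{m\geq 0}\frac1{m!}\,(\pi_m)_*\prod_{i=n+1}^{n+m}\psi_i\big(1-B_0(\psi_i)\big),$$
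where $\pi_m$ forgets $m$ points. This equals $\exp(-\sum_j a_j\kappa_j)$ with $\sum_j a_ju^j=\log B_0$, so its pullback to $\Mb_{g,n+1}$ is $\mathsf K\,B_0(\psi_{n+1})$. The $4$-spin relations of Pandharipande, Pixton and Zvonkine \cite[Theorem 5]{PPZ}, with their variable rescaled, say that for $i\in\{0,2\}$ the degree $d$ part of $B_i(\psi)\mathsf K$ vanishes on $\M_{g,1}$ whenever $4d>2g-2+i$. Both relations hold for $d=k+1$.

Let $v=(B_0-B_2)/u$, and let $\theta$ be the degree $k$ part of $v(\psi)\mathsf K$. Then $\psi\theta$ vanishes on $\M_{g,1}$. Since $\lambda_g\lambda_{g-1}$ vanishes on every boundary divisor of $\Mb_{g,1}$, fact (A) shows that
$$\lambda_g\lambda_{g-1}\theta\cap[\Mb_{g,1}]\in H_{2k}(\Mb_{g,1})$$
is interior. Let $\sigma^gP_k$ be its symbol. We must show that $\int\lambda_g\lambda_{g-1}\theta\kappa_k\neq 0$.

Faber's intersection formula \cite{GeP, Givental, LX} states that
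$$\int_{\Mb_{g,n}}\lambda_g\lambda_{g-1}\prod_i\psi_i^{k_i}=c_g\frac{(2g-3+n)!}{\prod_i(2k_i-1)!!}$$
when all $k_i\geq 1$ and $\sum k_i=g-2+n$, with $c_g\neq 0$. By the string equation it also holds when one $k_i$ is zero. Define a linear map $\cL$ by $\cL(u^j)=z^{2j-1}/(2j-1)!!$, and put $X=z^2/2$ and $Y_j=\cL(u^{j+1}B_0)$. Our integral is
$$\sum_{m\geq 0}\frac1{m!}\int_{\Mb_{g,2+m}}\lambda_g\lambda_{g-1}\,v(\psi_1)\,\psi_2^{k+1}B_0(\psi_2)\prod_{i=3}^{m+2}\psi_i\big(1-B_0(\psi_i)\big).$$
By Faber's formula and the binomial series this equals
\begin{equation}\label{eq:residue}
c_g\,(2g-1)!\,\Res_{z=0}\ Y_k\,Y_0^{-2g}\,\cL(v)\,dX .
\end{equation}

For any series $B(u)$ we have $d\cL(uB)=\cL(B)\,dX$ and, integrating term by term, $(2\pi u)^{-1/2}\int_{\mathbb R} e^{-X/u}\,d\cL(uB)=B(u)$. Define the odd series $Y=z+\cdots$ by $X=Y^2/2-Y^4/4$. Expanding $e^{Y^4/4u}$ shows that the same Gaussian integral takes $dY$ to $B_0$ and $2Y^2dY$ to $B_0-B_2$. Hence $Y_0=Y$ and $\cL(u^2v)=2Y^3/3$, and so
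$$\cL(v)\,dX=d\Big(\frac{2Y}{1-Y^2}\Big),\qquad Y_j=\int_0^YY_{j-1}\,(Y-Y^3)\,dY .$$
Thus $Y_k$ is an odd polynomial in $Y$ of degree $4k+1=2g-1$, with $Y_k(1)>0$ and $Y_k'(1)=0$. The form in \eqref{eq:residue} is rational in $Y$. Its only poles other than $0$ are $\pm1$, and each has residue $-2gY_k(1)$. So the residue at $0$ is $4gY_k(1)\neq 0$.
\end{proof}

\begin{example}
For $k=1$ we have $\theta=\frac32(5\psi-\kappa_1)$ on $\Mb_{3,1}$. Faber's formula gives $\kappa_1\psi=5\psi^2$ and $\kappa_1^2=9\psi^2$ after integration against $\lambda_3\lambda_2$. So $\psi\theta$ integrates to zero and $\kappa_1\theta$ does not.
\end{example}

\begin{prop}\label{prop:F}
There is a non-zero $F\in\Lambda_{10}$, not involving $t_1$, such that $|F|\leq|\sigma|^{-39/2}$ for every degenerate seminorm.
\end{prop}
\begin{proof}
Fix a degenerate seminorm. Define operators $C_n$ on $W$ by
$$(C_nz)(w)=z(m_{n+2}(\iota,\ldots,\iota,w)).$$
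They are self-adjoint and preserve $L$. We have $C_0z=\langle\iota,z\rangle\iota$ by \eqref{eq:character}, and also $\langle C_1z,w\rangle=b(z,w)$ and $C_1\iota=\mu$. Let
$$L':=\sigma L+\sum_{p\geq 1}\cO\, C_1^p\iota .$$
Since $\langle C_1^p\iota,C_1^q\iota\rangle=b(\mu,C_1^{p+q-2}\iota)$, degeneracy gives
\begin{equation}\label{eq:lattices}
\langle L,L'\rangle\subset\sigma\cO,\qquad \langle L',L'\rangle\subset\sigma^{3/2}\cO .
\end{equation}

Let $\iota+Z\in W[[s,u]]$ be the series obtained from $e^{s\partial}S$ by putting $x=\iota$. Then $Z$ has no constant term. Put $\zeta=1+\langle\iota,Z\rangle/\sigma$. Take $w=x$ in \eqref{eq:b}, apply $e^{s\partial}$, and put $x=\iota$. This gives
$$u\frac{\partial Z}{\partial s}=\sigma\zeta\,(\iota+Z)-\sum_{n\geq 0}\frac{s^n}{n!}C_n(\iota+Z).$$
In the variables $\bar s=s/\sigma$ and $\bar u=u/\sigma^2$ it reads
\begin{equation}\label{eq:riccati}
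\zeta Z=\sum_{n\geq 1}\sigma^{n-1}\frac{\bar s^n}{n!}C_n(\iota+Z)+\bar u\frac{\partial Z}{\partial\bar s}.
\end{equation}
Give $\bar s$ weight $1$ and $\bar u$ weight $2$. Then \eqref{eq:riccati} determines $Z$ recursively by weight, and by \eqref{eq:lattices} it shows inductively that $Z\in L'[[\bar s,\bar u]]$ and $\zeta\in\cO[[\bar s,\bar u]]$. Pair \eqref{eq:riccati} with $\iota/\sigma$ and use \eqref{eq:lattices} again. We get
$$\zeta(\zeta-1)\equiv X_1\bar s+X_2\bar s^2+\bar u\frac{\partial\zeta}{\partial\bar s}\pmod{\sigma^{1/2}\cO},$$
where $X_1=b(\iota,\iota)/\sigma$ and $X_2=\langle\iota,C_2\iota\rangle/2$ lie in $\cO$. This congruence determines $\zeta$ recursively. So, modulo $\sigma^{1/2}$, the coefficient of $\bar s^0\bar u^k$ in $\zeta$ is a universal polynomial in $\bQ[X_1,X_2]$. It is homogeneous of degree $k$ if we put $\deg X_i=i$.

Write $1/(\tau(u)\tau(-u))=\sum_kw_ku^k$. By \eqref{eq:c}, at $s=0$ we have
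$$\sum_k\sigma^{2k}w_k\bar u^k=\zeta(\bar u)+\zeta(-\bar u)-1+\sigma^{-1}\langle Z(\bar u),Z(-\bar u)\rangle,$$
and the last term vanishes modulo $\sigma^{1/2}$. Hence $\sigma^{2k}w_k$ is also congruent to a universal polynomial of degree $k$ in $X_1$ and $X_2$.

The elements $w_2,w_4,\ldots$ are free generators of $\bQ[t_2,t_4,\ldots]$. There are seven monomials of degree $10$ in them, and only six in $X_1$ and $X_2$. So some non-zero rational combination $F$ of the seven, independent of the seminorm, satisfies $\sigma^{20}F\in\sigma^{1/2}\cO$.
\end{proof}

\begin{prop}\label{prop:P}
There are integers $g_0$, $d_0$ with $d_0>0.504\,g_0$, and a non-zero $P\in\Lambda_{d_0}$ not involving $t_1$, such that $\sigma^{g_0}P$ is integral over $A$.
\end{prop}
\begin{proof}
Recall that if a set of positive integers has density $\rho>0$ and greatest common divisor $1$, then the number of partitions of $n$ with parts in that set is $\exp\big((\pi+o(1))\sqrt{2\rho n/3}\big)$ \cite{Nathanson}.

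Let $m$ be large and $n=4200m$. The polynomials $P'\in\Lambda_n$ not involving $t_1$ form a space of dimension $\exp\big((\pi+o(1))\sqrt{2800m}\big)$. We impose two sets of linear conditions on $P'$.
\begin{enumerate}[(i)]
\item By Proposition \ref{prop:Pk} we have $\Lambda=\bQ[P_1,P_2,\ldots]$. We ask that $P'$ involve only monomials in the $P_k$ with at most $m$ factors. The number of conditions is the number of partitions of $n$ with more than $m$ parts. Subtracting $1$ from each part shows that this is at most $n$ times the number of partitions of $4199m$.
\item We ask that $\ord P'\geq 6299m$. The number of conditions is at most the number of partitions of integers less than $6299m$ into parts not congruent to $2$ modulo $3$.
\end{enumerate}
Both $\frac23\cdot 4199$ and $\frac49\cdot 6299$ are less than $2800$. So a non-zero solution $P'$ exists when $m$ is large.

Put $P=F^{200m}P'$, $d_0=6200m$ and $g=12301m$. By (ii), $\ord P\geq 6299m=3d_0-g$. By (i), $\sigma^{8401m}P'$ is regular, and by Proposition \ref{prop:F} we have $|\sigma^{3900m}F^{200m}|\leq 1$ at every degenerate seminorm. So $|\sigma^gP|\leq 1$ at every degenerate seminorm. Proposition \ref{prop:criterion} shows that we may take $g_0=g+1$, and $d_0>0.504\,g_0$ as soon as $m\geq 2$.
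\end{proof}

We can now prove Theorem \ref{thm:Nonvanishing}. Take $P$, $g_0$, $d_0$ from Proposition \ref{prop:P}. By Proposition \ref{prop:powers} there is an $r$ such that each $\sigma^{r+kg_0}P^k$ is the symbol of an interior class. Fix $0<\varepsilon<\frac14$ with $0.504\,g_0/d_0+C\varepsilon<1$.

Let $g$ be large and $\frac{g-1}2\leq d\leq 0.504\,g$. Write $d=kd_0+l$ with $\varepsilon g\leq l<\varepsilon g+d_0$. Then $r+kg_0+Cl\leq g$. By Lemma \ref{lem:symbol}, for each monomial $Q$ of degree $l$ in $t_2,t_3,\ldots$ there is therefore an interior class in $H_{2d}(\Mb_{g,1})$ with symbol $\sigma^gP^kQ$. There are at least $e^{c\sqrt g}$ such monomials, for a constant $c>0$, and these symbols are linearly independent.

The classes thus define independent linear functionals on the $\kappa$-polynomials of degree $d$. The functionals vanish on multiples of $\kappa_1$, because the symbols do not involve $t_1$. They also vanish on every relation in $R^d(\M_g)$. Indeed, $\kappa_j$ pulls back to $\kappa_j-\psi_0^j$ on $\M_{g,1}$, so by (A) a relation becomes on $\Mb_{g,1}$ a multiple of $\psi_0$ plus pushforwards from the boundary. We have found $e^{c\sqrt g}$ independent functionals on $R^d(\M_g)/\kappa_1R^{d-1}(\M_g)$, as required. \qed

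\section{Proof of Theorem \ref{thm:Main}}

We use the Descent Lemma of Cattani, Kaplan and Schmid (\cite[Lemma 1.16]{CKS}, in the form \cite[Theorem 3.2]{Cattani}). Let $Y$ be a smooth proper Deligne--Mumford stack of dimension $n$ with projective coarse space, so that $H^*(Y)$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. Let $\ell$ be an ample class and $\Theta$ a product of $j$ nef classes. Applying the Descent Lemma $j$ times shows that
$$\ell^{\,i}:\Theta\cdot H^{n-j-i}(Y)\lra\Theta\cdot H^{n-j+i}(Y)$$
is an isomorphism for all $i\geq 0$. Theorem \ref{thm:Main} is a consequence of Theorem \ref{thm:Nonvanishing} and the following application of this fact.

\begin{prop}
If $\frac{g-1}{2}\leq d\leq g-2$ then $\dim K^d_g\geq\dim R^d(\M_g)/\kappa_1R^{d-1}(\M_g)$.
\end{prop}
\begin{proof}
Put $d'=g-2-d<d$. We must show that $\dim\kappa_1R^{d-1}(\M_g)$ is at least the rank of \eqref{eq:pairing}. For this it is enough to show that if $Q$ is a $\kappa$-polynomial of degree $d'$ and $\kappa_1^{d-d'}Q$ vanishes on $\M_g$, then $Q\in K^{d'}_g$.

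Let $Y$ be the fibre square over $\Mb_g$ of the bundle of one-dimensional quotients of the Hodge bundle $\mathbb E$, and let $\ell_1,\ell_2$ be its two hyperplane classes. It has dimension $5g-5$. The $\ell_i$ are nef \cite{Fujita} and $\kappa_1$ is ample on $\Mb_g$ \cite{Cornalba}, so $\ell=\kappa_1+\ell_1+\ell_2$ is ample. Put $\Theta=\ell_1^{2g-1}\ell_2^{2g-2}$.

Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$ \cite{Mumford} shows that $\Theta\ell_1^i\ell_2^j$ pushes forward to $\lambda_{g+i}\lambda_{g-1+j}$, and that this is zero unless $i=j=0$. By the projective bundle theorem, $\ell_1\Theta=\ell_2\Theta=0$, and a class on $\Mb_g$ is annihilated by $\Theta$ if and only if it is annihilated by $\lambda_g\lambda_{g-1}$.

If $\kappa_1^{d-d'}Q$ vanishes on $\M_g$, then by (A) it is annihilated by $\lambda_g\lambda_{g-1}$ on $\Mb_g$. So $\ell^{\,d-d'}\Theta Q=0$. Since $(5g-5)-(4g-3)-(d-d')=2d'$, the Descent Lemma gives $\Theta Q=0$. Hence $\lambda_g\lambda_{g-1}Q=0$, and $Q\in K^{d'}_g$.
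\end{proof}

\end{document}
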